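\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{keylemma}[theorem]{Key Lemma}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\clA}{\mathcal A}
\newcommand{\clB}{\mathcal B}
\newcommand{\clE}{\mathcal E}
\newcommand{\clH}{\mathcal H}
\newcommand{\clK}{\mathcal K}
\newcommand{\clL}{\mathcal L}
\newcommand{\clO}{\mathcal O}
\newcommand{\eum}{\mathfrak m}
\newcommand{\eup}{\mathfrak p}
\newcommand{\euD}{\mathfrak D}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\sw}{sw}
\DeclareMathOperator{\ord}{ord}
\newcommand{\lettered}[2]{\par\medskip\noindent #1) \textit{#2}\par\nopagebreak\smallskip}

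\title{Lifting curves by counting dimensions:\\
a short proof of the Oort Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the Oort Conjecture, including Pop's boundedness
result for the ring of definition. The branch points of the lifting come from
a triangular system of Witt vector equations in characteristic $p$, which has
the required solutions for dimension reasons. We use neither the lifting
theorem of Obus--Wewers nor Pop's reduction to it.
\end{abstract}

\maketitle

\section{Introduction}

This note gives a new proof of the theorem of \textsc{Obus--Wewers} and
\textsc{Pop} that Galois covers of curves with cyclic inertia lift from
characteristic $p$ to characteristic zero. The setting is the following. Fix a
prime $p$. Throughout, $k$ is an algebraically closed field of characteristic
$p$, and a \emph{finite extension} of its Witt ring $W(k)$ is a discrete
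valuation ring $R\supset W(k)$ which is finite over $W(k)$. For a finite group
$G$, a $G$-cover $Y\to X$ of complete smooth $k$-curves \emph{lifts smoothly
over $R$} if it is the special fiber of a $G$-cover of complete smooth
$R$-curves. Not every cover lifts, since the Hurwitz bound on automorphism
groups fails in characteristic $p$. The following prediction goes back to
\textsc{Oort}~\cite{Oo}.

\medskip
\textbf{Oort Conjecture.} \textit{Every $G$-cover of complete smooth
$k$-curves whose inertia groups are cyclic lifts smoothly over some finite
extension of $W(k)$.}
\medskip

Likewise, a $G$-extension $k[[t]]\hookrightarrow k[[z]]$ lifts smoothly over
$R$ if it is the reduction of a $G$-extension $R[[T]]\hookrightarrow R[[Z]]$.
The \textbf{local Oort Conjecture} says that such an $R$ exists whenever $G$
is cyclic. It implies the global one by Fact~\ref{LGP} below.

\smallskip
\textbf{Notation:} For a cyclic extension $k[[t]]\hookrightarrow k[[z]]$, we
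write $\deg_p(\euD)$ for the degree of the different of its maximal
subextension of $p$-power degree. For a cover with cyclic inertia,
$\deg_p(\euD_x)$ is this number for the local extension at
$x\in X$.\footnote{This is the invariant which governs the proof in the first
version of \cite{Po}, although the wording there could suggest the $p$-adic
valuation of $\deg(\euD)$. A bound on that valuation cannot suffice. It is at
most $1$ for every $\Z/p^n$-extension with first upper jumps $1,\,p+1$. In a
lifting of such an extension over $R$, a generator has a fixed point of degree
at most $2$ over $\Quot(R)$, and its multiplier there is a primitive $p^n$-th
root of unity. So no single $R$ works for all $n$.}

\begin{theorem}\label{OC}
The Oort Conjecture is true. More precisely, to each $\delta$ one can attach an
algebraic integer $\pi_\delta$, independent of $k$, such that the following
lift smoothly over $W(k)[\pi_\delta]$:
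\begin{enumerate}
\item[1)] every cyclic extension $k[[t]]\hookrightarrow k[[z]]$ with
$\deg_p(\euD)\le\delta$;
\item[2)] every $G$-cover $Y\to X$ of complete smooth $k$-curves with cyclic
inertia groups such that $\deg_p(\euD_x)\le\delta$ for all $x\in X$.
\end{enumerate}
\end{theorem}

\textbf{Historical Note:} Tame covers lift by Grothendieck's theory. Inertia
groups with $p$-part of order $p$ were treated by
\textsc{Oort--Sekiguchi--Suwa}~\cite{OSS}, and those with $p$-part of order
$p^2$ by \textsc{Green--Matignon}~\cite{GM}. \textsc{Obus--Wewers}~\cite{OW}
lifted $\Z/p^n$-extensions under a restriction on the upper jumps. They argue
by induction on $n$, improving a candidate lifting step by step with the help
of Kato's refined Swan conductor. \textsc{Pop}~\cite{Po} deduced
Theorem~\ref{OC} from their result. He deforms a given cover in characteristic
$p$ until the restriction holds, and then specializes, using ultraproducts and
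alterations in the first version of his paper. To our knowledge this is the
only earlier proof. The recent work on dihedral groups by
\textsc{Kalita--Ray}~\cite{KR} and \textsc{Hayashi}~\cite{Ha} quotes it for
the cyclic case.

\smallskip
\textbf{About the proof:} Consider a $\Z/p^n$-extension with upper jumps
$m_1<\dots<m_n=N$. As in \cite{GM} and \cite{OW}, we look for a lifting of the
form
\[
y^{p^n}=\prod_{j=1}^N(1-a_j/T)^{e_j},
\qquad p^l\mid e_j\ \text{ for }\ j>m_l .
\]
Write $a_j=b_j^{p^{n+1}}$. It turns out that the reduction of this equation is
controlled by relations
\[
\sum_j e_j[b_j]^d=([\eps]-1)\,M_d,\qquad d\ge1,
\]
in $W_n(R/p)$, where $\eps$ is a primitive $p^{n+1}$-th root of unity. The
residues of the $M_d$ give the coefficients of the Artin--Schreier--Witt
equation, see Proposition~\ref{transfer}. These relations make sense in
characteristic $p$ with $\eps$ a \emph{variable}. We encode them in a scheme
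$\clH$, whose fiber at $\eps=1$ contains all the extensions to be lifted.
Counting equations shows that every component of $\clH$ has dimension at least
$N+1$. The equations are triangular, and this shows that the fiber at $\eps=1$
has dimension at most $N$. Hence every point deforms away from $\eps=1$. This is
Key Lemma~\ref{key}. It treats all jumps at once, with no induction along the
tower and no estimates for the position of the branch points.

What is new here is the scheme $\clH$ and its application through
Proposition~\ref{transfer}. The other ideas have the following sources. Lifting
by a dimension count is familiar from abelian varieties \cite{NO} and K3
surfaces \cite{De1}. Power sum equations for branch points, in the last layer of
a tower, occur in \cite{Ob2}, \cite{KR} and \cite{Ha}, and the last two papers
lift their solutions by a finite flatness argument. The element $[\eps]-1$ comes
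from Fontaine's theory, and changing the characteristic through $R/p$ is an
idea of Krasner and \textsc{Deligne}~\cite{De2}. Lemmas~\ref{small}
and~\ref{kummer} are a form of the theory of Dwork exponentials due to
\textsc{Matsuda}~\cite{Ma} and \textsc{Pulita}~\cite{Pu}. Its relation to
Sekiguchi--Suwa theory and to the lifting problem is discussed in \cite{Ke} and
\cite{DN}. Finally, working over $k[[\varpi]]$ first, and deriving boundedness
from a parameter space of finite type, are ideas of \cite{Po}.

Besides textbook material, we quote three results: the conductor of a monomial
Witt vector, the local-global principle, and Epp's theorem on eliminating wild
ramification. The last one is needed only for boundedness.

\section{Recalling known facts}

From now on $n\ge1$, $q=p^n$, $K=k((t))$, and $\F=\overline{\F}_p\subset k$.

\lettered{A}{Witt vectors and upper jumps}

For a ring $A$, let $W(A)$ be the ring of Witt vectors $w=(w_0,w_1,\dots)$, and
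let $W_n(A)=W(A)/V^nW(A)$. Teichm\"uller lifts, Frobenius and Verschiebung
satisfy
\[
F[a]=[a^p],\qquad FV=p,\qquad V(w\cdot Fw')=Vw\cdot w'.
\]
If $pA=0$, then $F$ raises each component to the $p$-th power and so acts on
$W_n(A)$. In that case $VF=p$, and $w\in W_n(A)$ is a unit if and only if $w_0$
is a unit.

Let $\kappa$ be a field of characteristic $p$, and $f\in W_n(\kappa)$. We write
$\kappa_f$ for the field generated by a solution
$w\in W_n(\kappa^{\rm sep})$ of $w-Fw=f$. By Artin--Schreier--Witt theory,
$f\mapsto(\sigma\mapsto\sigma w-w)$ identifies $W_n(\kappa)/(1-F)W_n(\kappa)$
with the group of $\Z/q$-valued Galois characters of~$\kappa$.

The Swan conductor $\sw(\psi)$ of a Galois character $\psi$ of $K$ is the
largest upper jump of the extension it cuts out, and is $0$ if $\psi$ is tame.
If finitely many characters have pairwise distinct Swan conductors, then the
Swan conductor of their sum is the largest of these. For $a\in k^\times$ and
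$d\ge 1$ prime to $p$, the character of $[at^{-d}]\in W_r(K)$ has Swan conductor
$p^{r-1}d$, see e.g.\ \cite[Theorem~1.1]{Ga2}. This gives the following normal
form, which for finite residue fields is found in \cite{KW}.

\begin{lemma}\label{normal}
Let $L|K$ be cyclic of degree $q$, with upper jumps $m_1<\dots<m_n$. Then
$L=K_f$ for a finite sum $f=\sum_{p\nmid d}f_d[t]^{-d}$ with $d\ge1$ and
$f_d\in W_n(k)$, and
\[
m_l=\max\{\,p^id \mid i\ge0,\ p^if_d\not\equiv0 \bmod p^l\,\},
\qquad l=1,\dots,n.
\]
\end{lemma}

\begin{proof}
Let $H=W_n(K)/(1-F)W_n(K)$. Since $V=p+(1-F)V$, we have $H/pH=K/(1-F)K$, which
is generated by the monomials $at^{-d}$ with $d\ge1$ prime to $p$. As $qH=0$,
the vectors $[at^{-d}]$ generate $H$. This gives $f$. Write
$f_d=\sum_i p^i[a_{d,i}]$. Modulo $p^l$, the character of a nonzero term
$p^i[a_{d,i}t^{-d}]$ is trivial if $i\ge l$, and has Swan conductor
$p^{l-1-i}d$ if $i<l$. These numbers are pairwise distinct, so the largest of
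them is $m_l$.
\end{proof}

\lettered{B}{Criteria for smooth lifting}

The local-global principle is due to \textsc{Garuti}~\cite{Ga1},
\textsc{Green--Matignon}~\cite{GM} and \textsc{Bertin--M\'ezard}~\cite{BM}; see
also \cite[Theorem~3.1]{Ob1}.

\begin{fact}\label{LGP}
Let $R$ be a finite extension of $W(k)$. A $G$-cover $Y\to X$ of complete smooth
$k$-curves lifts smoothly over $R$ if all the local extensions
$\widehat\clO_{X,x}\hookrightarrow\widehat\clO_{Y,y}$ at closed points
$y\mapsto x$ lift smoothly over $R$.
\end{fact}

Let $R$ be a finite extension of $W(k)$ with uniformizer $\pi$. Set
$\clA=R[[T]]$ and $\clK=\Quot(\clA)$, and let $\clO$ be the completion of
$\clA_{(\pi)}$. The residue field of $\clO$ is $K$, with $T\mapsto t$. We need
the following form of the different criterion of \textsc{Kato}~\cite{Ka} and
\textsc{Green--Matignon}~\cite{GM}.

\begin{lemma}\label{smooth}
Let $\clL|\clK$ be abelian with group $G$. Suppose that $(\pi)$ is unramified
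and inert in $\clL$, with residue extension $k((z))|K$. Suppose also that each
character $\psi\ne1$ of $G$ is ramified at no more than $\sw(\psi)+1$ geometric
points of the open disc $\Spec\clA[1/\pi]$, where $\sw$ refers to $k((z))|K$.
Then the normalization $\clB$ of $\clA$ in $\clL$ is a smooth lifting of
$k[[t]]\hookrightarrow k[[z]]$.
\end{lemma}

\begin{proof}
The ring $\clB$ is normal and finite over the two-dimensional regular local ring
$\clA$, hence free over it. Let $\Delta\in\clA$ be its discriminant. The ring
$\clB/\pi$ is free over $k[[t]]$, and $(\clB/\pi)[1/t]=k((z))$. So it is a
subring of $k[[z]]$ of some finite colength $\ell$. The conductor-discriminant
formula \cite[VI, \S3]{Se} gives
\[
\ord_t(\Delta\bmod\pi)=2\ell+\sum_{\psi\ne1}\big(\sw(\psi)+1\big).
\]
By Weierstrass preparation, the left side counts the geometric zeros of $\Delta$
in the open disc, with multiplicity. Ramification there is tame, so a point with
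inertia of order $e$ has multiplicity $|G|-|G|/e$. This is the number of
characters ramified at that point. The hypothesis therefore forces $\ell=0$.
Thus $\clB/\pi=k[[z]]$, and $\clB=R[[Z]]$ for any lift $Z$ of~$z$.
\end{proof}

\lettered{C}{Kummer equations via the Artin--Hasse exponential}

Let $C$ be a complete discrete valuation ring of characteristic zero, with
maximal ideal $\eum$ and residue field $\kappa$ of characteristic $p$. Using
$\exp$ and $\log$ one sees that
\begin{equation}\label{powers}
1+p^{r+2}C\subset(1+\eum)^{p^r},\qquad r\ge0.
\end{equation}
Let $W(\eum)$ be the kernel of $W(C)\to W(\kappa)$, and set
\[
I=I(C)=\{\,w\in W(\eum)\mid w_i\to0\ \text{ as }\ i\to\infty\,\}.
\]
Clearly $w\in I$ if and only if $Vw\in I$. Moreover, $I$ is an $F$-stable ideal
of $W(C)$. Indeed, let $w,w'\in I$ and $y\in W(C)$, and give $w_j$ and $w_j'$ the
weight $p^j$. The $i$-th components of $w+w'$, $wy$ and $Fw$ are isobaric
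polynomials of weight at least $p^i$ in the $w_j,w'_j$. So they vanish modulo
any given power of $\eum$ when $i$ is large.

The Artin--Hasse series $E(x)=\exp\big(\sum_{i\ge0} x^{p^i}/p^i\big)=1+x+\cdots$
has coefficients in $\Z_{(p)}$. Comparing logarithms gives
\begin{equation}\label{AH}
1-x=\prod_{p\nmid d}E(x^d)^{-1/d},\qquad
\prod_{i\ge0}E(w_ix^{p^i})=\exp\Big(\sum_{i\ge0}w^{(i)}x^{p^i}/p^i\Big),
\end{equation}
where the $w^{(i)}$ are the ghost components of $w$. For $w\in I$, the
coefficients of the second series tend to zero, so we may set $x=1$. We obtain a
group homomorphism
\[
\clE:I\to1+\eum,\qquad \clE(w)=\prod_{i\ge0}E(w_i),
\qquad\text{with}\quad \clE(Vw)=\clE(w).
\]

\begin{lemma}\label{small}
Let $\rho\in C$ be a root of unity of order $p^r>1$, and let $c=[\rho]-1$. Then
$p^rc$ and $c-Vc$ lie in $I$, and $\clE(c-Vc)\equiv\rho \bmod(\rho-1)^2$.
\end{lemma}

\begin{proof}
We have $c\cdot V^rw=V^r(F^rc\cdot w)=0$ for all $w$, and
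$W(\eum)\subset I+V^rW(C)$. Hence $c\,W(\eum)\subset I$. Since
$p^r-V^r1\in W(\eum)$, we get $p^rc=c\,(p^r-V^r1)\in I$.

Membership in $I$ can be tested after a finite extension of $C$, so we may
assume that $\rho=\tau^p$ with $\tau\in C$. Then $c=F([\tau]-1)$, and therefore
\[
c-Vc=([\tau]-1)\big(1+[\tau]+\dots+[\tau]^{p-1}-V1\big).
\]
The second factor lies in $W(\eum)$. So $c-Vc\in I$ by the first paragraph,
applied to $\tau$.

Finally, over the torsion free ring $\Z[\lambda]/(\lambda^2)$ the vector
$[1+\lambda]-1$ has ghost components $p^i\lambda$. Thus
$(1-V)([1+\lambda]-1)$ has ghost components $(\lambda,0,0,\dots)$, and so equals
$[\lambda]$. Now substitute $\lambda=\rho-1$ and apply $\clE$.
\end{proof}

\begin{lemma}\label{kummer}
Let $\zeta\in C$ be a primitive $q$-th root of unity, and let $c=[\zeta]-1$. Let
$g\in W(C)$ have image $f\in W_n(\kappa)$. Then a $q$-th root of $\clE(qcg)$
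generates the unramified extension of $\Quot(C)$ with residue field $\kappa_f$.
\end{lemma}

\begin{proof}
Let $C'$ be the completion of the maximal unramified extension $C^{\rm nr}$ of
$C$, and let $\eum'$ be its maximal ideal. The group
$\Gamma={\rm Gal}(\kappa^{\rm sep}|\kappa)$ acts on $C'$. By Lemma~\ref{small}
there is a $\Gamma$-equivariant homomorphism
\[
\theta:W(C')\to1+\eum',\qquad \theta(w)=\clE\big((c-Vc)\,w\big).
\]
Since $qc\in I$ and $V(qc)\cdot w=V(qc\cdot Fw)$, it satisfies
\begin{equation}\label{dwork}
\theta(w)^q=\clE(qc\,w)/\clE(qc\,Fw)=\clE\big(qc\,(w-Fw)\big).
\end{equation}
In particular $\theta(1)^q=1$. As $\theta(1)\equiv\zeta\bmod(\zeta-1)^2$, the
root of unity $\theta(1)$ has order exactly~$q$.

The $i$-th component of $Fw$ is $w_i^p$ plus $p$ times a polynomial without
constant term. So $F$ maps $W(\eum'^j)$ into $W(\eum'^{j+1})$ for $j\geq 1$, and
$1-F$ is bijective on $W(\eum')$. On $W(\kappa^{\rm sep})$, the map $1-F$ is
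surjective with kernel $\Z_p$. Hence it is surjective on $W(C')$, and reduction
identifies its kernel there with $\Z_p$. By \eqref{dwork}, $\theta$ is trivial
on $q\Z_p$, so $\theta(a)=\theta(1)^a$ for $a\in\Z_p$.

Choose $w\in W(C')$ with $w-Fw=g$, and put $u=\theta(w)$. Then $u^q=\clE(qcg)$.
Being algebraic over $C$, the element $u$ lies in $C^{\rm nr}$ by Krasner's
lemma. For $\sigma\in\Gamma$ we have $\chi(\sigma):=\sigma w-w\in\Z_p$ and
$\sigma u=\theta(1)^{\chi(\sigma)}u$. So the stabilizer of $u$ is the kernel of
$\chi\bmod q$, and $\chi\bmod q$ is the character of $f$.
\end{proof}

\section{The power sum problem in characteristic $p$}

Fix integers $1\le m_1<\dots<m_n=N$. We call a sequence $(\mu_d)_{d\ge1}$ in
$W_n(k)$ \emph{admissible} if
\[
\mu_{pd}=p\,F\mu_d\ \text{ for all } d,\qquad
\mu_d\equiv0\bmod p^l\ \text{ for } d>m_l,\ \ 1\le l\le n .
\]
In particular, $\mu_d=0$ for $d>N$.

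\begin{keylemma}\label{key}
There is a finite list of finitely generated integral $\F$-algebras $A$,
depending only on $m_1,\dots,m_n$, with the following properties. Each $A$ is
equipped with elements $\eps\ne1$ and $b_1,\dots,b_N$, with vectors
$M_d\in W_n(A)$ for $d\ge1$, and with integers $e_1,\dots,e_N$, such that:
\begin{enumerate}
\item[1)] $\sum_{j=1}^Ne_j[b_j]^d=([\eps]-1)M_d$ for all $d\ge1$.
\item[2)] $p^l$ divides $e_j$ whenever $j>m_l$.
\item[3)] For every $k$ and every admissible sequence $(\mu_d)$ in $W_n(k)$,
some $A$ in the list has an $\F$-homomorphism $A\to k$ under which
$\eps\mapsto1$, $b_j\mapsto0$ and $M_d\mapsto\mu_d$ for all $j,d$.
\end{enumerate}
\end{keylemma}

The rings $A$ will be the coordinate rings of the irreducible components of a
scheme $\clH$, which we now define.

\lettered{A}{The equations}

For $1\le i\le N$, let $v_i$ be the number of indices $l$ with $m_l<i$. Thus
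$0=v_1\le\dots\le v_N<n$. Let $P$ be the polynomial ring over $\F$ in the
variables $\eps,b_1,\dots,b_N$ and $\ell_{i,r}$, where $1\le i\le N$ and
$v_i\le r<n$. Put $b_0=0$ and
\begin{align*}
\ell_i&=(0,\dots,0,\ell_{i,v_i},\dots,\ell_{i,n-1})\in V^{v_i}W_n(P),
   && 1\le i\le N,\\
Q_i&=\prod_{0\le j<i}(x-[b_j])\in W_n(P)[x], && 1\le i\le N+1,\\
\eta&=1+[\eps]+\dots+[\eps]^{p-1}\in W_n(P).
\end{align*}
The quotient of ideals $(Q_i)/(Q_{N+1})$ is a free $W_n(P)$-module with basis
$Q_i,\dots,Q_N$. Since $Q_1=x$, there is a unique $W_n(P)$-linear form
\[
\Lambda:xW_n(P)[x]\to W_n(P)
\]
which vanishes on $(Q_{N+1})$ and satisfies $\Lambda(Q_i)=\ell_i$ for $i\le N$.
We set $M_d=\Lambda(x^d)$.

Let $\varphi$ be the ring endomorphism of $W_n(P)[x]$ which is $F$ on the
coefficients and sends $x$ to $x^p$. Let $\clH\subset\Spec P$ be the closed
subscheme on which
\begin{equation}\label{frob}
\Lambda(\varphi g)=\eta\cdot F\big(\Lambda(g)\big)
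\qquad\text{for all } g\in xW_n(P)[x].
\end{equation}
Both sides are $F$-semilinear in $g$. So \eqref{frob} says precisely that
$M_{pd}=\eta\,FM_d$ for all $d\ge1$.

In the basis $Q_i$ these conditions become a finite triangular system. Indeed,
$\varphi Q_i=H_iQ_i$ with
\[
H_i=\prod_{0\le j<i}\big(x^{p-1}+x^{p-2}[b_j]+\dots+[b_j]^{p-1}\big).
\]
Thus $\varphi$ preserves each ideal $(Q_i)$. In particular, both sides of
\eqref{frob} vanish on $(Q_{N+1})$, and it suffices to impose \eqref{frob} for
$g=Q_1,\dots,Q_N$. These $N$ equations have the form
\begin{equation}\label{triang}
\alpha_i\ell_i-\eta\,F\ell_i+\sum_{j>i}\gamma_{ij}\ell_j=0,
\qquad i=1,\dots,N,
\end{equation}
where $\alpha_i=H_i([b_i])$ and the $\gamma_{ij}$ are integer polynomials in
$[b_1],\dots,[b_N]$. The $0$-th components of $\alpha_i$ and $\eta$ are
\begin{equation}\label{diag}
(\alpha_i)_0=\prod_{0\le j<i}(b_i-b_j)^{p-1},\qquad \eta_0=(\eps-1)^{p-1}.
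\end{equation}

\lettered{B}{Counting dimensions}

\begin{lemma}\label{count}
The function $D=(\eps-1)\prod_{0\le j<i\le N}(b_i-b_j)$ does not vanish
identically on any irreducible component of $\clH$.
\end{lemma}

\begin{proof}
Since $v_j\ge v_i$ for $j>i$, the left side of the $i$-th equation
\eqref{triang} lies in the ideal $V^{v_i}W_n(P)$. So this equation amounts to
$n-v_i$ polynomial equations. Altogether there are as many equations as there
are variables $\ell_{i,r}$. By Krull's height theorem, every irreducible
component of $\clH$ has dimension at least $N+1$. It remains to show that the
zero locus of $D$ in $\clH$ has dimension at most $N$.

Fix $(\eps,b)\in\F^{N+1}$, and solve \eqref{triang} in the order
$i=N,\dots,1$. Once $\ell_{i+1},\dots,\ell_N$ are chosen, $\ell_i$ is confined to
one coset of the algebraic group
\[
U_i=\{\,w\in W_n(\F)\mid \alpha_iw=\eta\,Fw\,\}.
\]
Hence the fiber of $\clH$ over $(\eps,b)$ has dimension at most
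$\sum_i\dim U_i$.

If at least one of $\alpha,\beta\in W_n(\F)$ is a unit, then $\alpha-\beta F$ has
finite kernel on $W_n(\F)$. Indeed, on each quotient
$p^rW_n(\F)/p^{r+1}W_n(\F)\cong\F$, $0\le r<n$, it induces the nonzero polynomial
map $u\mapsto\alpha_0u-\beta_0u^p$. By \eqref{diag}, the group $U_i$ is therefore
finite unless
\begin{equation}\label{collide}
\eps=1\quad\text{and}\quad b_i\in\{b_0,\dots,b_{i-1}\}.
\end{equation}
If \eqref{collide} holds, then $\eta=p$ and $\alpha_i=p\alpha$ for some
$\alpha\in W_n(\F)$. So $U_i$ is the preimage under $\alpha-F$ of the
one-dimensional group $p^{n-1}W_n(\F)$. As $\alpha-F$ has finite kernel,
$\dim U_i\le1$.

Thus the fibers with $\eps\ne1$ are finite, and the part of $\{D=0\}$ where
$\eps\ne1$ has dimension at most $N$. For $\eps=1$, consider those $b\in\F^N$ for
which \eqref{collide} holds for exactly $r$ indices~$i$. They form a locally
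closed set of dimension $N-r$, and the fibers over it have dimension at most
$r$. So the locus $\eps=1$ in $\clH$ has dimension at most $N$ as well.
\end{proof}

\lettered{C}{End of the proof of Key Lemma~\ref{key}}

Let $A$ be the coordinate ring of a reduced irreducible component of $\clH$, and
let $\Omega=\Quot(A)$. We keep the notation $\eps,b_j,M_d,\Lambda$ after base
change to $A$ or $\Omega$. By Lemma~\ref{count} we have $\eps\ne1$, and
$b_0,\dots,b_N$ are distinct in $\Omega$. The matrix
$\big(Q_i([b_j])\big)_{1\le i,j\le N}$ over $W_n(\Omega)$ has zero entries for
$j<i$ and units on the diagonal. Hence there are unique $e_j\in W_n(\Omega)$
such that
\begin{equation}\label{quad}
([\eps]-1)\,\Lambda(g)=\sum_{j=1}^Ne_j\,g([b_j])
\end{equation}
for $g=Q_1,\dots,Q_N$. Descending induction on $j$ shows that
$e_j\in V^{v_j}W_n(\Omega)$. Both sides of \eqref{quad} vanish on $(Q_{N+1})$, so
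\eqref{quad} holds for all $g\in xW_n(\Omega)[x]$.

We have $F([\eps]-1)=([\eps]-1)\eta$ and $(\varphi g)([b_j])=F\big(g([b_j])\big)$.
Therefore \eqref{frob} and \eqref{quad} give
\[
\sum_je_j\,F\big(g([b_j])\big)=([\eps]-1)\Lambda(\varphi g)
=F\big(([\eps]-1)\Lambda(g)\big)=\sum_jF(e_j)\,F\big(g([b_j])\big).
\]
The matrix $\big(F(Q_i([b_j]))\big)$ is invertible, so $Fe_j=e_j$. Thus $e_j$
lies in $W_n(\F_p)=\Z/q$, and is divisible there by $p^{v_j}$. Representing the
$e_j$ by integers, we get 2). Taking $g=x^d$ in \eqref{quad}, we get~1).

For 3), consider the $k$-point of $\Spec P$ given by $\eps=1$, $b_j=0$ and
$\ell_i=\mu_i$. It exists because $\mu_i\in p^{v_i}W_n(k)=V^{v_i}W_n(k)$. At this
point $Q_i=x^i$, so $M_d=\mu_d$ for all $d$. Also $\eta=p$, so \eqref{frob} holds
by admissibility. The point thus lies on $\clH$, hence on one of its irreducible
components. \qed

\section{Proof of Theorem~\ref{OC}}

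We fix $\overline\Q\subset\overline\Q_p$ and identify the residue field of
$\overline\Q_p$ with $\F$. For each $k$ we embed $\overline\Q_p$ in an algebraic
closure of $W(k)[1/p]$, compatibly with $\F\subset k$. Let $\xi$ be a primitive
$pq$-th root of unity.

\lettered{A}{From power sums to Kummer equations}

Let $R$ be a finite extension of $W(k)$ containing $\xi$, and let $\clO$ be as in
section~2,~B).

\begin{proposition}\label{transfer}
Let $b_1,\dots,b_N$ lie in the maximal ideal of $R$, let $e_1,\dots,e_N\in\Z$,
and let $M_d\in W(R)$ for $d\ge1$ prime to $p$. Suppose that for all such $d$
\[
\sum_je_j[b_j]^d=([\xi]-1)M_d\quad\text{in } W_n(R/p),
\]
and that almost all of the images $\mu_d\in W_n(k)$ of the $M_d$ vanish. Put
\[
\Phi=\prod_j\big(1-b_j^{pq}/T\big)^{e_j},\qquad
f=\sum_{p\nmid d}d^{-1}F^{n+1}(\mu_d)\,[t]^{-d}\in W_n(K).
\]
Then a $q$-th root of $\Phi$ generates the unramified extension of $\Quot(\clO)$
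with residue field~$K_f$.
\end{proposition}

\begin{proof}
We use section~2,~C) with $C=\clO$, and write $\sim$ for equality in $1+\eum$ up
to $q$-th powers. Put $c'=[\xi]-1$ and $c=Fc'=[\xi^p]-1$, and let
$S_d=\sum_je_j[b_j]^d\in I$. By hypothesis,
\begin{equation}\label{split}
S_d=c'M_d+\sum_{i<n}V^i[z_i]+V^ny
\end{equation}
for some $z_i\in pR$ and $y\in W(R)$ depending on $d$. Lemma~\ref{small} gives
$V^nc'\equiv c'\bmod I$. Hence
\[
V^n(y+c'F^nM_d)=V^ny+V^n(c')M_d\equiv V^ny+c'M_d\equiv0 \mod I.
\]
So $y+c'F^nM_d$ lies in $I$, and so does its Frobenius image
$u:=Fy+c\,F^{n+1}M_d$. Now apply $F^{n+1}$ to \eqref{split}. Since
$F^{n+1}c'=0$ and $F^{n+1}V^ny=qFy$, we get
\[
F^{n+1}S_d=-qc\,F^{n+1}M_d+qu+\sum_{i<n}p^i\big[z_i^{p^{n+1-i}}\big].
\]
Multiply by $[T]^{-d}$ and apply $\clE$. The term $qu$ contributes a $q$-th
power. Since $p^{n+1-i}\ge n-i+2$, the element
$E\big(z_i^{p^{n+1-i}}T^{-d}\big)$ is a $p^{n-i}$-th power by \eqref{powers}. So
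the last sum also contributes a $q$-th power. Therefore
\[
\Phi_d:=\prod_jE\big((b_j^{pq}/T)^d\big)^{e_j}
=\clE\big(F^{n+1}(S_d)[T]^{-d}\big)
\sim\clE\big(qc\,F^{n+1}(M_d)[T]^{-d}\big)^{-1}.
\]
By \eqref{AH} we have $\Phi=\prod_{p\nmid d}\Phi_d^{-1/d}$, and $\Phi_d\to1$.
Choose $d_0$ such that $\mu_d=0$ and $\Phi_d\in1+p^{n+2}\clO$ for $d>d_0$. The
product over $d>d_0$ is a $q$-th power by \eqref{powers}. Hence
\[
\Phi\sim\clE(qcg),\qquad
g=\sum_{p\nmid d,\ d\le d_0}d^{-1}F^{n+1}(M_d)[T]^{-d}\in W(\clO).
\]
The image of $g$ in $W_n(K)$ is $f$, so Lemma~\ref{kummer} applies with
$\zeta=\xi^p$.
\end{proof}

\lettered{B}{Specializing $\eps$ to a root of unity}

For boundedness we use the following theorem of \textsc{Epp}~\cite{Ep}, see also
\cite{Ku}.

\begin{fact}\label{epp}
Let $O$ be a discrete valuation ring of residue characteristic $p$ which
dominates a discrete valuation ring $O_0$. Suppose that the largest perfect
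subfield of the residue field of $O$ is separable algebraic over the residue
field of $O_0$. Then there are a finite extension $K_1$ of $\Quot(O_0)$, and a
localization $O'$ at a maximal ideal of the normalization of $O$ in a compositum
$K_1\Quot(O)$, such that a uniformizer of $O_1:=O'\cap K_1$ is a uniformizer of
$O'$.
\end{fact}

\begin{proposition}\label{special}
Let $A$ be a finitely generated integral $\F$-algebra, and let $\eps\in A$,
$\eps\ne1$. There is an algebraic integer $\pi$ with the following property. For
every $k$, the ring $R=W(k)[\pi]$ is a finite extension of $W(k)$ containing
$\xi$, and every $\F$-homomorphism $A\to k$ with $\eps\mapsto1$ lifts to a ring
homomorphism $A\to R/p$ with $\eps\mapsto\xi$.
\end{proposition}

\begin{proof}
Put $\varpi=\eps-1$. If $\varpi$ is a unit, take $\pi=\xi$. Otherwise $\varpi$ is
transcendental over $\F$, and we argue in two steps.

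\smallskip
\textbf{Step 1.} \textit{There is a finite extension
$\F[[\varpi]]\subset\F[[s]]$ such that, for every $k$, every $\F$-homomorphism
$A/\varpi\to k$ lifts to an $\F[\varpi]$-homomorphism $A\to k[[s]]$.}

Let $\eup$ be a prime of $A$ containing $\varpi$. Normalizing the blowup of
$\eup$, we find a discrete valuation ring $O$ which dominates $A_\eup$ and is
essentially of finite type over $\F$. Its residue field is finitely generated
over $\F$, so its largest perfect subfield is $\F$. Apply Fact~\ref{epp} with
$O_0=\F[\varpi]_{(\varpi)}$, and let $s$ be a uniformizer of $O_1$. Then $O'$ is
flat and essentially of finite type over $O_1$, and $O'/s$ is a field extension
of the perfect field $O_1/s=\F$. Hence $O'$ is a localization of a smooth
$O_1$-algebra $A'$, which we may choose to contain $A$.

The image of $\Spec A'/s$ in $\Spec A/\varpi$ is constructible and contains
$\eup$. Every $k$-point in this image comes from a $k$-point of $\Spec A'/s$,
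because $k$ is algebraically closed. By smoothness, the latter lifts to an
$O_1$-homomorphism $A'\to k[[s]]$. As $\eup$ varies, finitely many of these
images cover $\Spec A/\varpi$, since the constructible topology is compact. Now
embed the corresponding rings $\widehat O_1=\F[[s]]$ in a common finite extension
of $\F[[\varpi]]$.

\smallskip
\textbf{Step 2.} \textit{Passing to characteristic zero.}

Let $r=(p-1)q\ge2$. Sending $\xi$ to $1+\varpi$ identifies $W(k)[\xi]/p$ with
$k[\varpi]/(\varpi^r)$. Take the Eisenstein polynomial of $s$ over
$\F[[\varpi]]$ and reduce it modulo $\varpi^r$. Lift the result by replacing
$\varpi$ with $\xi-1$, and elements of $\F$ with their Teichm\"uller
representatives. The lift is monic, has algebraic integers as coefficients, and
is Eisenstein over $W(k)[\xi]$ because $r\ge2$. Let $\pi$ be one of its roots.
Then $R=W(k)[\xi][\pi]$ is a discrete valuation ring with uniformizer $\pi$ and
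residue field $k$, so $R=W(k)[\pi]$. By construction there is a $k$-isomorphism
\[
k[[s]]/(\varpi^r)\cong R/p,\qquad s\mapsto\pi,\quad 1+\varpi\mapsto\xi.
\]
Compose it with the homomorphisms given by Step~1.
\end{proof}

\begin{remark}
If $R$ is allowed to depend on the given homomorphism $A\to k$, then
Fact~\ref{epp} is not needed. Choose an irreducible curve in
$\Spec(A\otimes_\F k)$ through the given point on which $\varpi$ is not
identically zero. Normalizing and completing it gives $A\to k[[s]]$, and Step~2,
with $k$ in place of $\F$, gives a finite extension $R$ of $W(k)$. This suffices
for the Oort Conjecture itself.
\end{remark}

\lettered{C}{Conclusion of the proof}

Fix $m_1<\dots<m_n=N$. For each ring $A$ in the list of Key Lemma~\ref{key}, let
$\pi_A$ be the algebraic integer given by Proposition~\ref{special}.

Let $L=k((z))$ be cyclic over $K$ of degree $qh$ with $p\nmid h$, and suppose
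that its subextension of degree $q$ has upper jumps $m_1,\dots,m_n$. We claim
that $k[[t]]\hookrightarrow k[[z]]$ lifts smoothly over one of the rings
$W(k)[\pi_A]$. We have $L=K_f(t^{1/h})$, with $f=\sum f_d[t]^{-d}$ as in
Lemma~\ref{normal}. By that lemma, the sequence
\[
\mu_{p^id}:=p^id\,F^{\,i-n-1}(f_d),\qquad p\nmid d,\quad i\ge0,
\]
is admissible. Key Lemma~\ref{key},~3) gives a homomorphism $A\to k$. By
Proposition~\ref{special} it lifts to a homomorphism $A\to R/p$ with
$\eps\mapsto\xi$, where $R=W(k)[\pi_A]$. Lift the images of the $b_j$ to $R$, and
those of the $M_d$ to $W(R)$. By Key Lemma~\ref{key},~1) and~3), these lifts
satisfy the hypotheses of Proposition~\ref{transfer}, and the vector $f$ defined
there is our $f$. With $\Phi$ as in that proposition, set
\[
\clL=\clK\big(\Phi^{1/q},\,T^{1/h}\big).
\]
Since $R$ contains the $qh$-th roots of unity, $\clL|\clK$ is abelian of degree
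at most $qh$. Over $\Quot(\clO)$, the two roots generate the unramified extension
with residue field $L$, which has degree $qh$. Hence $(\pi_A)$ is unramified and
inert in $\clL$, with residue extension $L|K$.

Let $\psi\ne1$ be a character of ${\rm Gal}(\clL|\clK)={\rm Gal}(L|K)$ whose
$p$-part has order $p^l$. Then $\sw(\psi)=m_l$, where $m_0=0$. On the other hand,
the field cut out by $\psi$ is contained in $\clK(\Phi^{1/p^l},T^{1/h})$. By Key
Lemma~\ref{key},~2), its branch points in the open disc are among the $m_l+1$
points
\[
T=0\qquad\text{and}\qquad T=b_j^{pq},\quad 1\le j\le m_l.
\]
So Lemma~\ref{smooth} applies, and the claim is proved. A cyclic extension of
degree $h$ prime to $p$ lifts over $W(k)$ itself, by the equation $Z^h=T$.

Now let $\delta$ be given. Since
$\deg_p(\euD)=\sum_{l=1}^n(m_l+1)(p^l-p^{l-1})$, the condition
$\deg_p(\euD)\le\delta$ leaves only finitely many possibilities for
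$(n;m_1,\dots,m_n)$. Thus only finitely many $\pi_A$ occur, and they do not
depend on $k$. Choose a Galois number field containing all of them, and in it an
algebraic integer $\pi_\delta$ which is a uniformizer at every prime above $p$.
Then $W(k)[\pi_\delta]$ is the ring of integers of the compositum of this field
with $W(k)[1/p]$, whichever embedding is used. It therefore contains every
$W(k)[\pi_A]$. Assertion~1) of Theorem~\ref{OC} follows by base change, and
assertion~2) follows from 1) by Fact~\ref{LGP}. A cover has only finitely many
branch points, so 2) implies the Oort Conjecture. \qed

\end{document}
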